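\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Almost everywhere regularity for Hele-Shaw problems]{Almost everywhere regularity for two-phase Hele-Shaw problems without variational structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove partial regularity for arbitrary viscosity solutions of two-phase Hele-Shaw problems with a uniformly elliptic velocity law. The law may be nonlinear and anisotropic, and it may depend on space and time. We do not assume that the interface is flat, is a graph, or moves in one direction. Almost every point off the initial interface changes phase only finitely many times, and at each change the interface is asymptotically flat there. This holds even in a bounded measurable medium. If the law is $C^\alpha$ in space, each change of phase is made by a classical $C^{1,\alpha}$ front. The main observation is that, by Lebesgue differentiation of the flux, the problem blows up at almost every point to the classical obstacle problem. It is combined with an improvement of flatness for two phases, in which either phase may degenerate and the pressure may jump in time.
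\end{abstract}

\subjclass{35R35, 35B65, 35D40, 76D27}
\keywords{Hele-Shaw, two-phase free boundary problems, partial regularity, obstacle problem}

\maketitle

\section{Introduction}

In a two-phase Hele-Shaw problem a region of $\R^n$, $n\geq2$, is divided by a moving interface $\Gamma$ into two phases $\Omega^+$ and $\Omega^-$. The pressure $u=u^+-u^-$ has the sign of the phase, vanishes on $\Gamma$, and satisfies
\begin{alignat}{2}
\label{eq:harm} \Delta u&=0 &&\text{in }\Omega^+\cup\Omega^-,\\
\label{eq:law} V&=G(x,t,\nu,|Du^+|,|Du^-|)\qquad &&\text{on }\Gamma.
\end{alignat}
Here $\nu$ is the unit normal pointing into $\Omega^+$, and $V$ is the speed at which $\Omega^+$ expands. The classical problem has $u^-\equiv0$ and $V=|Du^+|$.

In the classical problem the time integral of $u$ solves an obstacle problem, and what is known about the interface of a general solution rests on this fact. The reduction fails for a nonlinear or anisotropic law. It also fails for two phases, where the interface may sweep the same region back and forth. Chang-Lara and Guillen \cite{CG} proved that flat fronts of the classical problem are $C^{1,\alpha}$ by linearizing to a fractional heat equation. They asked about regularity in heterogeneous media, for problems with no variational structure, and for two phases. The aim of this paper is to treat these three situations together, with no hypothesis on the shape of the interface.

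We fix $0<\lambda\leq\Lambda$, an exponent $\alpha\in(0,1)$ and a modulus of continuity $\omega$. The law $G(x,t,\nu,a,b)$, defined for $a,b\geq0$, is continuous, and is $C^1$ in $(\nu,a,b)$ where $a+b>0$. We assume:
\begin{enumerate}[label=(G\arabic*)]
\item $G(x,t,\nu,0,0)=0$, $\ \lambda\leq G_a\leq\Lambda$, $\ \lambda\leq-G_b\leq\Lambda$, and $|G_\nu|\leq\Lambda(a+b)$.
\item $|G(x,t,\nu,a,b)-G(y,t,\nu,a,b)|\leq\Lambda|x-y|^\alpha(a+b)$.
\item If $|\nu'-\nu|+|p|+|q|\leq\e\leq1/2$, then
\[
|G(x,t,\nu',a+ap,b+bq)-G-G_\nu\cdot(\nu'-\nu)-aG_ap-bG_bq|\leq\omega(\e)\e(a+b),
\]
where $G$ and its derivatives are evaluated at $(x,t,\nu,a,b)$.
\end{enumerate}
An example is $g_+(x,t,\nu)\Phi_+(a)-g_-(x,t,\nu)\Phi_-(b)$, where $\Phi_\pm(0)=0$, the functions $g_\pm$ and $\Phi'_\pm$ lie between positive constants, $a\Phi_\pm''(a)$ is bounded, and $g_\pm$ is continuous, uniformly $C^\alpha$ in $x$ and uniformly $C^2$ in $\nu$. One-phase problems are the case $u^-\equiv0$. By (G1), solutions satisfy the extremal inequalities
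\begin{equation}\label{eq:extremal}
\lambda|Du^+|-\Lambda|Du^-|\leq V\leq\Lambda|Du^+|-\lambda|Du^-|,
\end{equation}
which also cover media that are only bounded and measurable.

We say that a solution is \emph{$\e$-flat in $B_r(x)$ at time $t$} if there is an affine function $l$ with $|Dl|=1$ and
\[
\bar B_r(x)\cap\{\pm l\geq\e\}\subset\Omega^\pm(t).
\]
A point of $\Gamma$ is \emph{regular} if in a space-time neighborhood of it, after a rotation,
\[
\Omega^\pm=\{\pm(x_n-\phi(x',t))>0\},
\]
where $\phi$ is Lipschitz, $D\phi$ is $C^\alpha$ in space and time, and \eqref{eq:law} holds classically for almost every $t$. The remaining points form a relatively closed set $\Sigma$. Viscosity solutions are defined in Section \ref{sec:visc}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $u$ be a viscosity solution of \eqref{eq:harm}, \eqref{eq:extremal} in $B_1\times[0,1]$. For almost every $x\in B_1\setminus\Gamma(0)$ the following hold.
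\begin{enumerate}[label=(\alph*)]
\item The number $N(x)$ of times $t\in(0,1)$ with $(x,t)\in\Gamma$ is finite, and $x$ changes phase at each of them. Moreover, with $C=C(n,\lambda,\Lambda)$,
\[
\int_{B_{1/2}\setminus\Gamma(0)}N\,dx\leq C\int_0^1\!\!\int_{B_1}|u|\,dx\,dt.
\]
\item At each of these times, and for every $\e>0$, the solution is $\e r$-flat in $B_r(x)$ for all sufficiently small $r$.
\item If $u$ solves \eqref{eq:law} for a law satisfying {\rm(G1)--(G3)}, then each of these points $(x,t)$ is regular.
\end{enumerate}
In particular, in case {\rm(c)} the spatial projection of $\Sigma\cap\{0<t<1\}$ lies in the union of $\Gamma(0)$ and a null set.
\end{theorem}

Both exceptions are necessary. Fronts collide and holes close, and a corner of the initial interface may stay in place \cite{KLV}. For $G=a-b$ the stationary solution $x_1x_2$ is singular at all times. Part (c) relies on a local regularity theorem for flat fronts.

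\begin{theorem}\label{thm:flat}
Assume {\rm(G1)--(G3)} and let $L\geq1$. There are $\e_0,C>0$, depending only on $n,\lambda,\Lambda,\alpha,\omega,L$, with the following property. Let $u$ be a viscosity solution of \eqref{eq:harm}, \eqref{eq:law} in $B_3\times[t_0,t_2]$, and set $m(t)=\sup_{B_2}|u(\cdot,t)|$. Suppose that at each time $u$ is $\e_0$-flat in $B_2$ with respect to $x_n-A(t)$, for some $|A(t)|\leq1/2$, and that for some $t_1\leq t_2$
\[
\int_{t_0}^{t_2}m\,dt\leq L,\qquad\int_{t_0}^{t_1}\big(u^+(e_n,t)+u^-(-e_n,t)\big)dt\geq\frac1L.
\]
Then $\Omega^\pm=\{\pm(x_n-\phi(x',t))>0\}$ in $\{|x'|<1/2,\ |x_n|<3/4\}\times[t_1,t_2]$, with
\[
|D\phi(x',t)-D\phi(y',t')|\leq C\Big(|x'-y'|+\Big|\int_{t'}^tm\Big|\Big)^\alpha.
\]
The function $\phi$ is Lipschitz in time, and for almost every $t$
\[
\p_t\phi=-\sqrt{1+|D\phi|^2}\;G(x,t,\nu,|Du^+|,|Du^-|).
\]
\end{theorem}

The flatness hypothesis concerns only the interface. The pressure enters through two time integrals, so either phase may vanish or jump in time. The lower bound cannot be dropped, since an interface with no pressure does not move.

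\subsection{Literature overview}

Viscosity solutions were introduced for Hele-Shaw by Kim \cite{Kim03}, following the theory of Athanasopoulos, Caffarelli and Salsa for the two-phase Stefan problem \cite{ACS96,ACS98}.

\textbf{General solutions.} The reduction to the obstacle problem is due to Elliott and Janovsk\'y \cite{EJ}; see also Alazard and Koch \cite{AK}. Through it one can apply Caffarelli's theory \cite{Caf98} and the generic regularity theorem of Figalli, Ros-Oton and Serra \cite{FRS}. For the one-phase law $V=|Du|$ with a source term, Collins, Kim and Munoz \cite{CKM} describe the singularities by means of an obstacle problem whose right hand side involves the hitting time. These results are much finer than Theorem \ref{thm:main}, but they need one phase and a linear law. We know of no earlier partial regularity theorem for general solutions with a nonlinear law.

\textbf{Flat and Lipschitz fronts.} For one phase, regularity under a flatness or Lipschitz hypothesis was proved by Kim \cite{Kim06}, by Choi, Jerison and Kim \cite{CJK07,CJK09}, and in \cite{CG}. Kim and Zhang \cite{KZ} and Zhang \cite{Zhang} added source and drift terms.

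\textbf{Two phases.} Chang-Lara, Guillen and Schwab \cite{CGS} proved well-posedness for global graphs, with laws $G(a,b)$ obeying the ellipticity bounds in (G1). Abedin and Schwab \cite{AS} showed that global graphs of class $C^{1,\mathrm{Dini}}$ are $C^{1,\gamma}$. For the parabolic two-phase problem, flat fronts are treated in \cite{ACS98}, and the linearized problem in \cite{FGJ}.

\subsection{Overview of the method}

The proof has three parts.

\textbf{Sliding barriers.} In Section \ref{sec:prelim} we write the free boundary condition as a differential inequality for the position of a barrier sliding along the interface. Applied to balls, it shows that a phase cannot be invaded without flux, and that pressure opens a ball. The second statement is a two-phase form of the relation between time, distance and pressure in \cite{CJK07}.

\textbf{Improvement of flatness.} Sections \ref{sec:harnack} and \ref{sec:improve} follow the compactness method of De Silva \cite{DS} and of \cite{CG}. As in De Silva, Forcillo and Savin \cite{DFS}, the approximating slopes depend on time. The barrier in the Harnack inequality is the one used in \cite{Sil,CG}. Because the pressure converges only weakly in time, we use perturbed test functions in the sense of Evans \cite{Evans}. A change of clock and a moving frame then turn the limit into the fractional heat equation with constant coefficients.

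\textbf{The limiting obstacle problem.} Let $T(x)$ be the first time at which the interface reaches $x$. The flux $\Delta|u|\,dt$ is a finite measure, whatever the law. Hence near almost every $x$, and at times close to $T(x)$, nearly all of it lies on the graph of $T$, with nearly constant density. At small scales the front therefore passes only once, and $\int u^+dt$ solves the classical obstacle problem up to a small error. Section \ref{sec:limit} shows that the blow ups are half-space solutions at almost every point, and transfers their flatness back to the interface. The persistence of flatness to all smaller scales is in the spirit of Blank \cite{Blank}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $x=(x',x_n)$, $B_r'(z)$ for balls in $\R^{n-1}=\{x_n=0\}$, and $B_r^+(z)=B_r(z)\cap\{x_n>0\}$. The symbol $D$ in front of a function denotes its spatial gradient. Universal constants depend only on $n,\lambda,\Lambda,\alpha,\omega$. We set $|u|=u^++u^-$, and we define the \emph{flux measures}
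\[
\mu_t^\pm=\Delta u^\pm(\cdot,t),\qquad\mu^\pm=\mu_t^\pm\,dt,\qquad\mu=\mu^++\mu^-.
\]

Let $v\geq0$ be subharmonic. We use the bound $\Delta v(B_{r/2})\leq Cr^{n-2}\sup_{B_r}v$ and Jensen's formula
\begin{equation}\label{eq:jensen}
\frac1{|\p B_r|}\int_{\p B_r}v=v(0)+\int_0^r\frac{\Delta v(B_\rho)}{|\p B_\rho|}\,d\rho.
\end{equation}
It implies, for $R\geq1$,
\begin{equation}\label{eq:supflux}
v=0\text{ in }B_r\quad\Longrightarrow\quad\sup_{B_{Rr}}v\leq C_R\,r^{2-n}\Delta v(B_{2Rr}).
\end{equation}
If $v$ vanishes on one side of a $C^1$ hypersurface, then it vanishes on the hypersurface, by the mean value inequality.

\subsection{Viscosity Solutions}\label{sec:visc}

The pressure may vanish in a whole component of a phase, so we keep track of the phases as sets, as in \cite{KP}.

\begin{definition}\label{def:visc}
Let $U\subset\R^n$ be open, $Q=U\times[t_0,t_1]$, and let $\underline G\leq\overline G$ be continuous laws. A \emph{viscosity solution} of \eqref{eq:harm} with $\underline G\leq V\leq\overline G$ consists of disjoint relatively open sets $\Omega^\pm\subset Q$ and bounded Borel functions $u^\pm\geq0$ on $Q$ with the following properties. We put $\Gamma=Q\setminus(\Omega^+\cup\Omega^-)$.
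\begin{enumerate}[label=(\alph*)]
\item For each $t$, $u^\pm(\cdot,t)$ is subharmonic in $U$, harmonic in $\Omega^\pm(t)$, and zero almost everywhere outside $\Omega^\pm(t)$. The maps $t\mapsto u^\pm(\cdot,t)\in L^1_{loc}(U)$ are continuous at almost every $t$.
\item Each point of $Q\setminus\Omega^\pm$ with $t>t_0$ is a limit of points of the same set at earlier times.
\item Let $(x,t)\in\Gamma$, $t>t_0$ and $a,b\geq0$. Let $\psi$ be $C^2$ with $\psi(x,t)=0$ and $|D\psi(x,t)|=1$. If for some $r>0$
\[
\{\psi<0\}\subset\Omega^-,\quad u^+\leq a\psi^+,\quad u^-\geq b\psi^-\qquad\text{in }B_r(x)\times(t-r,t],
\]
then $\p_t\psi\leq\overline G(x,t,D\psi,a,b)$ at $(x,t)$. If instead $\{\psi>0\}\subset\Omega^+$, $u^+\geq a\psi^+$ and $u^-\leq b\psi^-$ there, then $\p_t\psi\geq\underline G(x,t,D\psi,a,b)$ at $(x,t)$.
\end{enumerate}
\end{definition}

We take $\underline G=\overline G=G$ for \eqref{eq:law}, and $\underline G=\lambda a-\Lambda b$, $\overline G=\Lambda a-\lambda b$ for \eqref{eq:extremal}. The continuity in (a) holds if $u$ is continuous, or if it is monotone in time. Condition (b) is the usual exclusion of nucleation. Requiring the test functions in (c) to be super- or subharmonic in each phase gives the same notion, as one sees by replacing $\psi$ with $\psi\mp C\psi^2$ and changing $a,b$ slightly.

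All our hypotheses are preserved by rotations, by the rescalings
\begin{equation}\label{eq:scale}
u\mapsto r^{-1}u(x_0+rx,\bar t+rt),\qquad0<r\leq1,
\end{equation}
and by exchanging the phases, which replaces $G$ with $-G(x,t,-\nu,b,a)$. ``By symmetry'' refers to this exchange.

Given $x\in\Gamma(t)$ and a unit vector $\nu$, we call $(a,b)\in[0,\infty)^2$ \emph{admissible slopes} if, as $y\to0$,
\[
u^+(x+y,t)\leq a(y\cdot\nu)^++o(|y|),\qquad u^-(x+y,t)\geq b(y\cdot\nu)^--o(|y|).
\]
This condition involves only the time $t$.

\begin{lemma}[Sliding barriers]\label{lem:slide}
For $t\in[t',t'']$ let $K(t)\subset U$ be a compact set moving by continuous translations. Let $t\mapsto\psi(\cdot,t)$ be Lipschitz with values in $C^2$, with $D\psi\neq0$ on $K(t)$. For $\theta_0\in\R$ define
\[
\theta(t)=\min\Big\{\theta_0,\ \min_{K(t)\setminus\Omega^-(t)}\psi(\cdot,t)\Big\}.
\]
Assume that, whenever $\theta(t)<\theta_0$, the minimum points stay at a fixed positive distance from $\p K(t)$. Then $\theta+Ct$ is nondecreasing for some $C$, so increments of $\theta$ are bounded below by integrals of $\theta'$. For almost every $t$, either $\theta(t)=\theta_0$ and $\theta'(t)=0$, or
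\begin{equation}\label{eq:slide}
\theta'(t)\geq\p_t\psi(x,t)-|D\psi(x,t)|\,\overline G(x,t,\nu,a,b),\qquad\nu=\frac{D\psi(x,t)}{|D\psi(x,t)|},
\end{equation}
for every minimum point $x$ and all admissible slopes $(a,b)$ at $x$.
\end{lemma}

\begin{proof}
The function $\theta$ is lower semicontinuous. If $\theta(t)<\theta_0$, a minimum point $x$ is a limit of points of $\Omega^-(t)$, so $x\in\Gamma(t)$.

We record a consequence of the boundary Lipschitz estimate in $C^2$ domains. Let $\tilde\psi\in C^2$ with $D\tilde\psi\neq0$, and let $\rho$ be small. Suppose that at some time, in $B_\rho(x)$,
\begin{equation}\label{eq:trap}
\{\tilde\psi<0\}\subset\Omega^-,\qquad u^+\leq a\tilde\psi^++\delta\rho,\qquad u^-\geq b\tilde\psi^--\delta\rho.
\end{equation}
The functions $u^+-a\tilde\psi$ in $\{\tilde\psi>0\}$ and $b\tilde\psi^--u^-$ in $\{\tilde\psi<0\}$ have Laplacian bounded below, and are nonpositive on $\{\tilde\psi=0\}$. Hence in $B_{\rho/2}(x)$
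\begin{equation}\label{eq:trap2}
u^+\leq(a+C(\delta+\rho))\tilde\psi^+,\qquad u^-\geq(b-C(\delta+\rho))^+\tilde\psi^-.
\end{equation}

Suppose that $\theta+Mt$ is not nondecreasing. Minimizing it over a suitable interval, we find $t$ with $\theta(t)<\theta_0$ and $\theta(s)\geq\theta(t)+M(t-s)$ for $s\leq t$ close to $t$. Let $M_0$ be the Lipschitz constant of $\psi$ in time, and
\[
\tilde\psi(y,s)=\psi(y,t)-\theta(t)+(M-M_0)(s-t).
\]
Then \eqref{eq:trap} holds at these times $s$ with $a=b=0$, a fixed $\rho$, and $\delta=\|u\|_\infty/\rho$. By \eqref{eq:trap2} and Definition \ref{def:visc}(c), $M$ is bounded by a constant. This proves the first claim.

At almost every $t$, the function $\theta$ is differentiable, $u^\pm$ is continuous in $L^1_{loc}$, and $\psi$ is differentiable in time uniformly in space. Fix such a $t$ with $\theta(t)<\theta_0$, a minimum point $x$, and $\delta>0$. Put
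\[
\tilde\psi(y,s)=\frac{\psi(y,t)-\theta(t)+(\p_t\psi(x,t)-\theta'(t)-\delta)(s-t)}{|D\psi(x,t)|}.
\]
Then $\{\tilde\psi<0\}\subset\Omega^-$ near $(x,t)$ for $s\leq t$. For small $\rho$, admissibility gives the two inequalities of \eqref{eq:trap} in $B_{2\rho}(x)$ at time $t$. Take averages over balls of radius $\delta\rho$ and use the continuity in $L^1_{loc}$. Since $u^+$ is subharmonic and $u^-$ is harmonic in $\{\tilde\psi<0\}$, we get \eqref{eq:trap} with $C\delta$ in place of $\delta$ for all $s\leq t$ close to $t$. We apply \eqref{eq:trap2} and Definition \ref{def:visc}(c), and let $\rho,\delta\to0$.
\end{proof}

\begin{lemma}[Balls]\label{lem:balls}
Let $u$ solve \eqref{eq:extremal}, let $\bar B_{4\rho}(y)\subset U$, and let $t'<t''$. There are constants $c,C>0$, depending on $n,\lambda,\Lambda$, such that the following hold for either choice of sign.
\begin{enumerate}[label=(\alph*)]
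\item If $B_\rho(y)\subset\Omega^\pm(t')$ and $\mu^\mp(B_{4\rho}(y)\times[t',t''])\leq c\rho^n$, then $B_{\rho/2}(y)\subset\Omega^\pm(t'')$.
\item Let $d(t)=\min\{\rho,\dist(y,U\setminus\Omega^\pm(t))\}$. For almost every $y$,
\[
d(t'')^2\geq\min\Big\{\rho^2,\ c\int_{t'}^{t''}u^\pm(y,t)\,dt\Big\}-C\rho\int_{B_{4\rho}(y)\times[t',t'']}|x-y|^{1-n}\,d\mu^\mp.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry we consider the ball in $\Omega^-$. On compact intervals where $d>0$ we apply Lemma \ref{lem:slide} with $\psi=|x-y|$ on an annulus. If $0<d<\rho$, a radial barrier and the Harnack inequality give admissible slopes
\[
a=Cd^{-1}\sup_{B_{2d}(y)}u^+,\qquad b=c\,d^{-1}u^-(y,t).
\]
By \eqref{eq:supflux}, for almost every such $t$,
\begin{equation}\label{eq:dist}
(d^2)'\geq c\,u^-(y,t)-C\sup_{B_{2d}(y)}u^+\geq c\,u^-(y,t)-Cd^{2-n}\mu^+_t(B_{4d}(y)).
\end{equation}
By Definition \ref{def:visc}(b), $d$ cannot jump down to zero. Hence $d^2+C\|u\|_\infty t$ is nondecreasing on the whole time interval.

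If (a) failed, there would be a first time with $d\leq\rho/2$. Integrating \eqref{eq:dist} up to that time gives a contradiction for small $c$.

For (b), the last term in \eqref{eq:dist} is at most $e(t):=C\rho\int_{B_{4\rho}(y)}|x-y|^{1-n}d\mu_t^+$. For almost every $y$ we have $u^-(y,t)=0$ at almost every time with $d(t)=0$. Thus $(d^2)'\geq cu^-(y,t)-e(t)$ almost everywhere on $\{d<\rho\}$, and $(d^2)'\geq-e(t)$ almost everywhere. We integrate from $t'$ if $d<\rho$ throughout, and otherwise from a time with $d=\rho$.
\end{proof}

\subsection{The obstacle problem}

We use the following classical facts; see \cite{Caf98}, \cite[Theorem II]{CKS} and \cite[Chapter 5]{PSU}.

\begin{theorem}\label{thm:obstacle}
Let $f>0$ be a constant, and let $W\geq0$ solve $\Delta W=f\one_{\{W>0\}}$ in $\R^n$ and vanish at some point. Then $W$ is convex and $|D^2W|\leq Cf$. If $\limsup_{R\to\infty}R^{-n}|\{W=0\}\cap B_R|>0$, then either $W\equiv0$ or $W$ is a \emph{half-space solution} $\frac f2(x\cdot\nu-A)_+^2$, with $|\nu|=1$ and $A\in\R$.
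\end{theorem}

\section{Harnack Inequality}\label{sec:harnack}

This section concerns the linearized problem $\Delta Z=0$ in $\{x_n>0\}$, $\p_tZ=\p_nZ$ on $\{x_n=0\}$, in the weak form in which it will arise.

Given a half ball $B_r^+(z)$, let $\Phi[\varphi,Z]$ be the bounded harmonic function equal to $\varphi\in C^3(\bar B'_r(z))$ on the flat part of the boundary and to $Z$ on the curved part. We set
\[
\cN[\varphi,Z]=\p_n\Phi[\varphi,Z](\cdot,0).
\]
This operator is linear in $(\varphi,Z)$ and increasing in $Z$, and $\cN[1,0]\leq0$.

\begin{definition}
Let $\underline h\leq\bar h$ be bounded functions on $B_R'\times(-R,0]$, lower and upper semicontinuous respectively. Let $Z$ be bounded and measurable on $B_R^+\times(-R,0)$. They form a \emph{relaxed solution} if:
\begin{enumerate}[label=(L\arabic*)]
\item For almost every $t$, $Z(\cdot,t)$ is harmonic, and its limit values at each $z\in B_R'$ lie in $[\underline h(z,t),\bar h(z,t)]$.
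\item Let $\bar B_r'(z)\subset B_R'$, and let $\varphi$ be Lipschitz on $[t',t'']\subset(-R,0]$ with values in $C^3(\bar B_r'(z))$. Suppose that $\varphi>\bar h$ when $t=t'$ and when $r/2\leq|x'-z|\leq r$, and that $\p_t\varphi\geq\cN[\varphi,Z]$ in $B'_{r/2}(z)$ for almost every $t$. Then $\varphi\geq\bar h$ on $\bar B_r'(z)\times[t',t'']$. The same holds for $\underline h$ with all inequalities between functions reversed.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:harnack}
For a relaxed solution, $\underline h=\bar h$, and this function is continuous.
\end{lemma}

\begin{proof}
The definition is invariant under translations, dilations of $(x,t)$, and affine changes of the values. So it suffices to prove the following: if the values of $\underline h,\bar h,Z$ lie in $[-1,1]$ on $\bar B_1^+\times[-1,0]$, then they lie in an interval of length $2-c$ on $B_c^+\times[-c,0]$, for a dimensional $c>0$. Iterating this gives a local H\"older modulus common to $\underline h$ and $\bar h$, and their equality.

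After a change of sign we may assume that $E=\{t\in[-1,-1/2]:Z(e_n/2,t)\leq0\}$ has measure at least $1/4$. We use the operator $\cN$ of the half ball $B_{1/2}^+$. The interior Harnack inequality for $1-Z$ and Hopf's lemma give
\[
\cN[1,Z]=\cN[0,Z-1]\leq-c_1\one_E(t)\quad\text{in }B'_{1/4}.
\]
Take $\zeta\in C_c^\infty(B'_{1/4})$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B'_{1/8}$. By Hopf's lemma $\cN[\zeta,0]>0$ where $\zeta=0$. By compactness, $-\cN[\zeta,0]\leq C_2\zeta$ on $\bar B'_{1/4}$. Let $p'=c_1\one_E-C_2p$ with $p(-1)=0$, and let $\varphi=1+\delta-p(t)\zeta$ with $\delta>0$. In $B'_{1/4}$,
\[
\p_t\varphi=-c_1\one_E\zeta+C_2p\zeta\geq\cN[1,Z]-p\,\cN[\zeta,0]\geq\cN[\varphi,Z].
\]
We apply (L2) and let $\delta\to0$. Since $p\geq c_3>0$ on $[-1/2,0]$, we get $\bar h\leq1-c_3$ on $B'_{1/8}\times[-1/2,0]$. By (L1) and the maximum principle, $Z\leq1-c_3/2$ in a smaller half ball at these times.
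\end{proof}

\begin{proposition}\label{prop:linear}
Let a relaxed solution be bounded by $M$, and write $h=\underline h=\bar h$. There are $C=C(n,R,M)$ and $p\in\R^{n-1}$ such that
\[
|h(x',t)-h(0,t)-p\cdot x'|\leq C(|x'|^2+|t||x'|)\qquad\text{for }|x'|,|t|\leq R/64,
\]
and $|p|\leq C$.
\end{proposition}

\begin{proof}
We normalize $R=4$. Let $g=\chi h$, where $\chi\in C_c^\infty(B_4')$ equals $1$ on $B_3'$. Let $P_s=e^{s\Delta^{1/2}}$ be the Poisson semigroup on $\R^{n-1}$, where $\Delta^{1/2}=-(-\Delta)^{1/2}$, and let $Pg$ be the bounded harmonic extension of $g$. By (L1), $Z-Pg$ vanishes on $B_3'$. So $f=\p_n(Z-Pg)(\cdot,0)$ has all its $x'$ derivatives bounded on $B'_{5/2}$, uniformly in time. With the operator $\cN$ of $B_2^+$, for smooth bounded $\varphi$ on $\R^{n-1}$ we have in $B_1'$
\begin{equation}\label{eq:Nsplit}
\cN[\varphi,Z]=\Delta^{1/2}\varphi+f+\cN[0,P(g-\varphi)]=\Delta^{1/2}\varphi+f+O(\|g-\varphi\|_\infty).
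\end{equation}

\textbf{Step 1: the equation.} Let $[t',t'+d]\subset[-3,0]$ with $d$ small. Choose $\tilde\chi\in C_c^\infty(B'_{5/2})$ equal to $1$ on $B_2'$, and a smooth $\zeta\geq0$ that vanishes on $B'_{1/2}$ and equals $1$ outside $B_1'$. For $\delta\leq d$ put
\[
\varphi=P_{t-t'+\delta}\,g(t')+\tilde\chi\int_{t'}^tf+\eta\zeta+C_0(\eta+d)(t-t')+\delta'.
\]
Since $g$ is uniformly continuous, we can choose $\eta=\eta(d)\to0$ so that the sum of the first two terms is within $\eta/2$ of $g(t)$. We choose $\delta'\to0$ as $\delta\to0$ so that $\varphi>g$ at time $t'$. By \eqref{eq:Nsplit}, $\p_t\varphi\geq\cN[\varphi,Z]$ in $B'_1$ if $C_0$ is large and $d$, then $\delta$, are small. We apply (L2), let $\delta\to0$, and argue in the same way from below. This gives
\[
g(t'+d)=P_d\,g(t')+\int_{t'}^{t'+d}f+o(d)\quad\text{in }B'_{1/2},
\]
uniformly in $t'$. Multiplying by a test function and summing over a partition of the time interval, we obtain $\p_tg=\Delta^{1/2}g+f$ in the sense of distributions in $B'_{1/2}\times(-3,0)$.

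\textbf{Step 2: regularity.} Fix $(x',t)\in B'_{1/8}\times[-1,0]$. Take $\chi_1\in C_c^\infty(B'_{1/2})$ equal to $1$ on $B'_{1/4}$, and a smooth $\chi_2(s)$ equal to $1$ on $[-2,0]$ and to $0$ near $-3$. We test the equation with $\chi_1(z)\chi_2(s)\mathsf P(z,s)$, where $\mathsf P(z,s)$ is the kernel of $P_{t-s}$ at $x'-z$. The result is
\[
g(x',t)=\int_{-3}^t\chi_2P_{t-s}(\chi_1f)(x')\,ds+\int_{-3}^t\!\int g\,\Big(\chi_2'\chi_1\mathsf P+\chi_2(\p_s+\Delta^{1/2})\big[(\chi_1-1)\mathsf P\big]\Big)dz\,ds.
\]
The last integral involves $\mathsf P$ only where $t-s\geq1$ or $|x'-z|\geq1/8$, and there $\mathsf P$ is smooth up to $s=t$. So all $x'$ derivatives of $g$ are bounded in $B'_{1/8}\times[-1,0]$. By the equation, $\p_tDg$ is bounded in $B'_{1/16}\times[-1,0]$. The estimate follows with $p=Dh(0,0)$.
\end{proof}

\section{Improvement of Flatness}\label{sec:improve}

Throughout this section $u$ solves \eqref{eq:law} and (G1)--(G3) hold. Fix $(x_0,\bar t)\in\Gamma$ and put
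\[
m_r(t)=r^{-1}\sup_{B_r(x_0)}|u(\cdot,t)|.
\]
The \emph{window} $I_r$ is the shortest interval $[t,\bar t]$ with $\int_{I_r}m_r=\tau r$, if there is one. The small universal constant $\tau$ is chosen so that
\begin{equation}\label{eq:window}
\int_t^{\bar t}m_r\leq\tau r\quad\Longrightarrow\quad\Gamma(t)\cap B_{r/100}(x_0)\neq\emptyset.
\end{equation}
This is possible because $\mu(B_{r/2}(x_0)\times[t,\bar t])\leq C\tau r^n$. If $B_{r/100}(x_0)$ lay in one phase at time $t$, Lemma \ref{lem:balls}(a) would put $x_0$ in that phase at time $\bar t$. We also require $\Lambda\tau$ to be smaller than a dimensional constant.

\begin{lemma}\label{lem:improve}
Let $(x_0,\bar t)=(0,0)$ and $K\geq1$. There are $C_1$ and $\rho_0\leq1/100$, depending on $K$, such that for each $\rho\leq\rho_0$ there is $\eta>0$ with the following property. Let $\e\leq\eta$ and assume:
\begin{enumerate}[label=(\alph*)]
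\item {\rm(G2)} holds with $\eta\e$ in place of $\Lambda$.
\item For $t\in I_1$, $u$ is $\e$-flat in $B_1$ with respect to $l=x_n-A(t)$, where $A$ is measurable.
\item There are measurable $a^\pm(t),\ell(t)\geq0$ with $\int_{I_1}\ell\leq\eta\e$ such that, for each $t\in I_1$ and each sign, in $B_1$
\[
\text{either}\quad|u^\pm-a^\pm l^\pm|\leq K\e a^\pm,\qquad\text{or}\quad a^\pm=0\ \text{ and }\ u^\pm\leq\ell.
\]
\end{enumerate}
Then $I_r\subset I_1$ for $r\in[\rho,1/100]$. Moreover there are a unit vector $\nu$ and a measurable function $\tilde A$ such that, for $t\in I_\rho$, $u$ is $C_1\rho^2\e$-flat in $B_\rho$ with respect to $x\cdot\nu-\tilde A(t)$.
\end{lemma}

\begin{proof}
We argue by contradiction with a sequence for which $\eta\to0$. We omit its index, and $o(\cdot)$ refers to this limit. Put $s=a^++a^-$.

\textbf{Step 1: windows.} By \eqref{eq:window}, $|A|\leq1/50$ on $I_1$. Hence $s\leq Cm_1$ and $m_1\leq2s+2\ell$, so that
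\[
\tau/3\leq\int_{I_1}s\leq C\tau.
\]
Let $r\in[\rho,1/100]$, and let $J\subset I_1$ be an interval ending at $0$ with $\int_Jm_r\leq\tau r$. By \eqref{eq:window}, $|A|\leq r/100+\e$ on $J$. Evaluating (c) at $\pm re_n/2$ gives $m_r\geq s/8$ on $J$, so $\int_Js\leq8\tau r<\tau/3$. Thus $J\neq I_1$. This proves that $I_r\subset I_1$ and $\int_{I_\rho}s\leq8\tau\rho$.

\textbf{Step 2: expansion of the law.} Evaluate $G$ and its derivatives at $(0,t,e_n,a^+,a^-)$, and put
\[
G_0(t)=G,\qquad\gamma(t)=a^+G_a-a^-G_b\in[\lambda s,\Lambda s],\qquad\mathbf c(t)=G_\nu\in\R^{n-1}.
\]
All three are zero when $s=0$. Fix $t$, and use translated coordinates $y$ in which $|l-y_n|\leq C\e$. In $B_{3/4}^+$ define
\[
w^+=\frac1\e\Big(\frac{u^+(y)}{a^+}-y_n\Big),\qquad w^-=\frac1\e\Big(y_n-\frac{u^-(y',-y_n)}{a^-}\Big),\qquad Z=\frac{a^+G_aw^+-a^-G_bw^-}\gamma.
\]
We set $w^\pm=0$ if $a^\pm=0$, and $Z=0$ if $s=0$. These functions are bounded by a constant depending on $K$, and they are harmonic where $y_n>C\e$.

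Suppose that $\{y_n<-\e\varphi(y')\}\subset\Omega^-(t)$ over $\bar B'_r(z)$, where $\varphi$ is bounded in $C^3$. Apply Lemma \ref{lem:slopes} to $u^+/a^+$ and to the reflection of $u^-/a^-$. Locally uniformly in $B_r^+(z)$, at times with $s>0$, we get
\begin{equation}\label{eq:Zbound}
Z\leq\Phi[\varphi,Z]+o(1).
\end{equation}
At a point of $\Gamma(t)$ on the graph and over $B'_{r/2}(z)$, we also get admissible slopes
\[
\bar a=a^+\big(1+\e\cN[\varphi,w^+]+o(\e)\big)+O(\ell),\qquad\bar b=a^-\big(1-\e\cN[\varphi,w^-]+o(\e)\big).
\]
The term $O(\ell)$ is needed only if $a^+=0$, where it comes from the boundary Lipschitz estimate. The normal at this point is $e_n+\e(D\varphi,0)+O(\e^2)$. By (a), (G1) and (G3),
\begin{equation}\label{eq:expand}
G(x,t,\nu,\bar a,\bar b)\leq G_0+\e\big(\gamma\,\cN[\varphi,Z]+\mathbf c\cdot D\varphi\big)+o(\e)s+C\ell.
\end{equation}

\textbf{Step 3: motion of the plane.} Let $\bar A(t)=\int_t^0G_0$. We claim that $|A-\bar A|\leq C\e$ on $I_1$. Apply Lemma \ref{lem:slide} with $\psi=x_n-\bar A(t)+100\e|x'|^2$, on $\{|x'|\leq1/2,\ |x_n|\leq1/2\}$, with $\theta_0$ large. By (b), $|\theta-(A-\bar A)|\leq\e$, and the minimum points satisfy $|x'|\leq1/7$ and $|x_n-A|\leq\e$. By \eqref{eq:expand} in the coordinates $y=x-A(t)e_n$,
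\[
\theta'\geq-C(\e s+\ell).
\]
Since $|A(0)|\leq\e$, integration from $t$ to $0$ gives $A(t)-\bar A(t)\leq C\e$. The lower bound follows by symmetry.

\textbf{Step 4: the limit.} From now on we use the frame and the clock
\[
y=x-\bar A(t)e_n-\int_t^0\mathbf c,\qquad\sigma(t)=-\int_t^0\gamma.
\]
By Step 1, $\sigma(I_1)\supset[-R,0]$ for a universal $R\leq1/2$, and $B_{3/4}$ in the new frame lies inside $B_1$. Define
\[
h^+(y',t)=\max\{h:(y',-\e h)\notin\Omega^-(t)\},\qquad h^-(y',t)=\min\{h:(y',-\e h)\notin\Omega^+(t)\},
\]
considering only points of $B_{3/4}$. Then $-C\leq h^-\leq h^+\leq C$ for $|y'|\leq1/2$. Let $\bar h(y',\sigma)$ be the supremum of all limits of $h^+$ along the sequence, at points whose coordinates $(y',\sigma(t))$ converge to $(y',\sigma)$. Define $\underline h$ in the same way from $h^-$, with an infimum.

Regard $Z$ as a function of $(y,\sigma)$. Along a subsequence it has a weak-$*$ limit $Z_\infty$, harmonic in $y$ for almost every $\sigma$. The time integrals of $Z$ converge locally uniformly in $B^+_{1/2}$. We claim that $(\underline h,\bar h,Z_\infty)$ is a relaxed solution. By symmetry it suffices to consider $\bar h$.

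Suppose that $\bar h<M$ on $\bar B'_r(z)\times[\sigma',\sigma'']$. By \eqref{eq:Zbound} with $\varphi=M$, we have $Z_\infty\leq M+C_My_n/r$ in $B^+_{r/2}(z)$ for almost every such $\sigma$. A countable family of such cylinders and constants gives (L1).

Let $\varphi$ be as in (L2) on $[\sigma',\sigma'']$. Take $\zeta\in C_c^\infty(B'_{3r/4}(z))$ equal to $1$ on $B'_{r/2}(z)$, and set
\[
\tilde\varphi=\varphi+\zeta\int_{\sigma'}^\sigma\cN[0,Z-Z_\infty].
\]
Then $\tilde\varphi\to\varphi$ in $C^3$, uniformly in $\sigma$. In $B'_{r/2}(z)$,
\[
\p_\sigma\tilde\varphi\geq\cN[\varphi,Z]\geq\cN[\tilde\varphi,Z]-o(1).
\]
Apply Lemma \ref{lem:slide} with $\psi=y_n+\e\tilde\varphi(y',\sigma(t))$ and $\theta_0=0$, on $\{|y'-z|\leq r,\ |y_n|\leq1/4\}$. Far enough along the sequence, $\theta=0$ at the initial time, and the minimum points lie over $B'_{r/2}(z)$ when $\theta<0$. At such a time the surface $\{\psi=\theta\}$ is the graph of $-\e(\tilde\varphi+|\theta|/\e)$, and $|\theta|/\e$ is bounded. We have
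\[
\p_t\psi=G_0+\e(\gamma\,\p_\sigma\tilde\varphi+\mathbf c\cdot D\tilde\varphi),\qquad|D\psi|=1+O(\e^2).
\]
So \eqref{eq:slide}, \eqref{eq:expand} and $\cN[1,0]\leq0$ give
\[
\theta'\geq\e\gamma\big(\p_\sigma\tilde\varphi-\cN[\tilde\varphi,Z]\big)-o(\e)s-C\ell\geq-o(\e)s-C\ell.
\]
Hence $\theta\geq-o(\e)$, that is, $h^+\leq\tilde\varphi+o(1)$. This proves (L2).

\textbf{Step 5: conclusion.} By Lemma \ref{lem:harnack}, $h^+$ and $h^-$ converge locally uniformly to the same function $h$. For $x\in\bar B_\rho$ and $t\in I_\rho$, Step 1 gives $|y'|+|\sigma|\leq C\rho$. If $\rho_0$ is small, Proposition \ref{prop:linear} shows that at these points
\[
|h^\pm-h(0,\sigma(t))-p\cdot y'|\leq C\rho^2+o(1).
\]
This is the required flatness, with $\nu$ parallel to $(\e p,1)$, once $C_1$ is large. We have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Since the phases are open, we may take $A$ piecewise constant. We fix constants in the following order.
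\begin{itemize}
\item $\kappa$, $K$ and $\delta_0$ are given by Lemma \ref{lem:pressure}.
\item $\rho=\kappa^J\leq\rho_0$ satisfies $C_1\rho^2\leq\rho^{1+\alpha}$, and $\eta$ is given by Lemma \ref{lem:improve}.
\item $\delta\leq\min\{\eta,\delta_0\}$ is small compared with $\kappa$, and $r_*\leq1/2$ satisfies $\Lambda r_*^\alpha\leq\eta\delta$. We put $r_k=r_*\kappa^k$ and $\e_k=\delta\kappa^{k\alpha}$.
\item $k_0$ is as in Lemma \ref{lem:pressure}, and is so large that $Lr_{k_0}$ is small and $L\kappa^{4k}r_k^{-2}\leq\eta\e_k$ for $k\geq k_0$.
\item $\e_0\leq\e_{k_0+J}\,r_{k_0+J}$.
\end{itemize}

Fix $\bar t\in[t_1,t_2]$ and $x_0\in\Gamma(\bar t)\cap B_1$. The window $I_{r_{k_0}}$ exists in $[t_0,\bar t]$. Otherwise, by \eqref{eq:window}, $\Gamma(t)$ would meet $B_{r_{k_0}/100}(x_0)$ for all $t\in[t_0,\bar t]$. The Harnack inequality and Hopf's lemma in the two half balls would then give $m_{r_{k_0}}\geq c(u^+(e_n,t)+u^-(-e_n,t))$. This forces $c/L\leq\tau r_{k_0}$, which is false.

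We prove by induction that the windows $I_{r_k}$, $k\geq k_0$, exist and are nested, and that
\begin{equation}\label{eq:Pk}
\text{for $t\in I_{r_k}$, $u$ is $\e_kr_k$-flat in $B_{r_k}(x_0)$ with respect to }l_k=x\cdot\nu_k-A_k(t).
\end{equation}
For $k\leq k_0+J$ this flatness holds at all times, with $\nu_k=e_n$, by the choice of $\e_0$.

Assume the claim up to some $k\geq k_0$. Let $k_0\leq i\leq k$ and $t\in I_{r_i}$. Then $u$ is flat at time $t$ at all the scales $r_0,\dots,r_i$. By \eqref{eq:window}, $|l_j(x_0)|\leq r_j/10$ for $j\leq i$. Since $l_j$ and $l_{j+1}$ separate the same two phases in $B_{r_{j+1}}(x_0)$, they differ there by at most $C_n\e_jr_j$. So Lemma \ref{lem:pressure} applies to $u^+$ and to $u^-$ in $B_{r_*}(x_0)$.

After the rescaling \eqref{eq:scale} by $r_i$ and a rotation, this is hypothesis (c) of Lemma \ref{lem:improve} with $\e=\e_i$ and $\ell=\kappa^{4i}m/r_i$. In the rescaled time, $\int\ell\leq L\kappa^{4i}r_i^{-2}\leq\eta\e_i$. Hypothesis (a) holds because $\Lambda r_i^\alpha\leq\eta\e_i$. The lemma with $i=k$ gives $I_{r_{k+1}}\subset I_{r_k}$. If $k+1>k_0+J$, the lemma with $i=k+1-J$ gives \eqref{eq:Pk} for $k+1$. The induction is complete.

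We have $|\nu_{k+1}-\nu_k|\leq C\e_k/\kappa$. So the $\nu_k$ stay close to $e_n$ and converge at the rate $r_k^\alpha$. As $x_0$ is arbitrary, \eqref{eq:Pk} at time $\bar t$ shows that over $B'_{3/4}$ the two phases are separated by the graph of a function $\phi(\cdot,\bar t)$ with bounded $C^{1,\alpha}$ norm. By the Schauder estimates, $u^\pm(\cdot,\bar t)$ is $C^{1,\alpha}$ up to the graph over $B'_{2/3}$, with norm at most $Cm(\bar t)$. Hence
\[
F(x',t)=\sqrt{1+|D\phi|^2}\;G(x,t,\nu,|Du^+|,|Du^-|),\qquad x=(x',\phi(x',t)),
\]
satisfies $\|F(\cdot,t)\|_{C^\alpha}\leq Cm(t)$.

Apply Lemma \ref{lem:slide} with $\psi=x_n+M|x'-z|^2$, where $z\in B'_{1/2}$ and $M$ is large. At a minimum point $D\psi=(-D\phi,1)$, and $(|Du^+|,|Du^-|)$ are admissible slopes. So $\theta'\geq-F$ at that point. As $M\to\infty$ the minimum points tend to $z$ and $\theta\to\phi(z,\cdot)$. Together with the symmetric inequality, this gives
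\[
\phi(z,t)-\phi(z,t')=-\int_{t'}^tF(z,s)\,ds.
\]
In particular $\|\phi(\cdot,t)-\phi(\cdot,t')\|_{C^\alpha}\leq C|\int_{t'}^tm|$. Interpolation with the $C^{1,\alpha}$ bound gives the estimate for $D\phi$ in time.
\end{proof}

\section{The Limiting Obstacle Problem}\label{sec:limit}

Let $u$ solve \eqref{eq:extremal} in $B_1\times[0,1]$. The measure $\bar\mu(E)=\mu(E\times[0,1])$ is locally finite, and
\begin{equation}\label{eq:mass}
\bar\mu(B_{1/2})\leq C\int_0^1\!\!\int_{B_1}|u|.
\end{equation}
Fix $t_*\in[0,1)$. With the convention $\inf\emptyset=\infty$, define
\[
T(x)=\inf\{t\geq t_*:(x,t)\notin\Omega^-\},\qquad X=\{t_*<T<1\},\qquad w_s=\int_{t_*}^su^+(\cdot,t)\,dt.
\]
The function $T$ is lower semicontinuous, and $(x,T(x))\in\Gamma$ for $x\in X$. The function $w_s$ is subharmonic, it vanishes on $\{T\geq s\}$, and $\Delta w_s=\mu^+(\cdot\times(t_*,s])$. By Lemma \ref{lem:balls}(a), for $x_0\in X$ and small $r$,
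\begin{equation}\label{eq:cost}
\mu^+\big(B_r(x_0)\times[t_*,T(x_0)]\big)\geq cr^n,
\end{equation}
with $c=c(n,\lambda,\Lambda)>0$.

We will take limits of
\begin{equation}\label{eq:Wk}
W_k(y)=r_k^{-2}w_{s_k}(x_0+r_ky),\qquad r_k\to0,
\end{equation}
at points where $\bar\mu(B_r(x_0))=O(r^n)$. At such a point, \eqref{eq:jensen} bounds the average of $W_k$ on $B_R$ between $W_k(0)$ and $W_k(0)+CR^2$, for every $R>0$. So if $W_k(0)$ is bounded, a subsequence converges in $L^1_{loc}(\R^n)$ to some $W\geq0$. If $W$ is continuous, then $W_k(0)\to W(0)$.

\subsection{Typical points}

\begin{lemma}\label{lem:typical}
Almost every $x_0\in X$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\bar\mu(B_r(x_0))=O(r^n)$.
\item There are constants $f^+>0$ and $f^-\geq0$ such that, whenever $r_k\to0$, $t_*\leq s_k'\leq s_k$ and $\limsup s_k\leq T(x_0)$, the measures
\[
\mu^\pm\big(\cdot\times(s_k',s_k]\big)-f^\pm\one_{\{s_k'<T\leq s_k\}}\,dx
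\]
have total variation $o(r_k^n)$ in $B_{r_k}(x_0)$.
\item $\limsup_{r\to0}r^{-n}|\{T\geq T(x_0)\}\cap B_r(x_0)|>0$.
\item $w_s(x_0)>0$ for every $s>T(x_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the differentiation theorem for Radon measures.

For (b), note that $\mu$ is carried by $\Gamma$. So its part in $\{t\geq t_*\}$ is carried by $\{t\geq T(x)\}$. Define measures on $B_1$ by
\[
\pi^\pm(E)=\mu^\pm\{(x,t):x\in E,\ t=T(x)\},\qquad\pi_\delta(E)=\mu\{(x,t):x\in E,\ T(x)<t\leq T(x)+\delta\}.
\]
As $\delta\downarrow0$, $\pi_\delta$ decreases to zero on compact sets. Hence its density decreases to zero almost everywhere. So for almost every $x_0$ there are constants $f^\pm$ with
\[
|\pi^\pm-f^\pm dx|(B_r(x_0))=o(r^n),\qquad\lim_{\delta\to0}\limsup_{r\to0}r^{-n}\pi_\delta(B_r(x_0))=0.
\]
Fix $\delta>0$. By lower semicontinuity, $s_k\leq T(x)+\delta$ for all $x\in B_{r_k}(x_0)$ once $k$ is large. In this ball, therefore, $\mu^\pm(\cdot\times(s_k',s_k])$ differs from the restriction of $\pi^\pm$ to $\{s_k'<T\leq s_k\}$ by at most $\pi_\delta$. This gives the estimate in (b), and then \eqref{eq:cost} gives $f^+>0$.

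For (c), fix $r_0>0$. Let $F$ be the set of $x\in X$ with $|\{T\geq T(x)\}\cap B_r(x)|\leq8^{-n}|B_r|$ for all $r\leq r_0$. It suffices to show that $|F|=0$. If not, there is a ball $B$ of radius $r\leq r_0/2$ with $|F\cap B|\geq|B|/2$. Choose $x\in F\cap B$ such that $T(x)$ is at most a median of $T$ on $F\cap B$. Then
\[
|\{T\geq T(x)\}\cap B_{2r}(x)|\geq|B|/4>8^{-n}|B_{2r}|,
\]
which contradicts $x\in F$.

For (d), it suffices to show that $\{x\in X:T(x)<s,\ w_s(x)=0\}$ is null for each rational $s$. Otherwise it contains a density point $x_0$ satisfying (a). A limit of \eqref{eq:Wk} with $s_k=s$ then vanishes almost everywhere. By \eqref{eq:cost} its Laplacian is not zero, a contradiction.
\end{proof}

From now on $x_0$ is a point as in Lemma \ref{lem:typical}, and $f=f^+$. A subscript $k$ denotes the rescaling \eqref{eq:scale} by $r_k$ about $x_0$, but we keep the original names for times.

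\begin{lemma}\label{lem:blowup}
Let $\limsup s_k\leq T(x_0)$, and suppose that $W_k\to W$ in $L^1_{loc}(\R^n)$. Then:
\begin{enumerate}[label=(\alph*)]
\item $\Delta W=f\one_{\{W>0\}}$, and $\one_{\{T_k\leq s_k\}}\to\one_{\{W>0\}}$ in $L^1_{loc}$.
\item Each compact subset of the interior of $\{W=0\}$ lies in $\Omega_k^-(s_k)$ for large $k$.
\item Each compact subset of $\{W>0\}$ lies in $\Omega_k^+(s_k)$ for large $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\vartheta$ be a weak-$*$ limit of $\one_{\{T_k\leq s_k\}}$. By Lemma \ref{lem:typical}(b), $\Delta W=f\vartheta$. In particular $W\in W^{2,p}_{loc}$ for all $p<\infty$, so $\vartheta=0$ almost everywhere on $\{W=0\}$. Since $W_k=0$ on $\{T_k>s_k\}$, we also have $W(1-\vartheta)=0$. Hence $\vartheta=\one_{\{W>0\}}$. Weak convergence of indicator functions to an indicator function is strong, so (a) follows.

Near an interior point of $\{W=0\}$, the flux $\mu_k^+$ up to time $s_k$ tends to zero. Any fixed ball lies in $\Omega_k^-(t_*)$ for large $k$. So (b) follows from Lemma \ref{lem:balls}(a).

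For (c), let $M=W(\bar y)>0$, and let $\rho>0$ be small. By continuity in $s$, we can choose $s_k'\leq s_k$ so that $W_k'=r_k^{-2}w_{s_k'}(x_0+r_k\cdot)$ has half the integral of $W_k$ on $B_\rho(\bar y)$. Along a subsequence $W_k'\to W'$, and (a) applies to $W'$. Since $0\leq W'\leq W$ and $|\Delta W'|\leq f$, the gradient of $W'$ near $\bar y$ is bounded independently of $\rho$. So for small $\rho$,
\[
W'\geq M/4\quad\text{and}\quad W-W'\geq M/4\qquad\text{in }B_{5\rho}(\bar y).
\]
By (a), $\one_{\{s_k'<T_k\leq s_k\}}\to0$ in $L^1(B_{5\rho}(\bar y))$. By Lemma \ref{lem:typical}(b),
\[
\mu_k^-\big(B_{5\rho}(\bar y)\times[s_k',s_k]\big)\to0.
\]

Apply Lemma \ref{lem:balls}(b) to $\Omega_k^+$ on $[s_k',s_k]$, with centers $y\in B_\rho(\bar y)$. The last term there tends to zero in $L^1(dy)$, and the time integral of $u_k^+(y,\cdot)$ tends to $W-W'$ in $L^1(dy)$. So there is $c_1\in(0,\rho)$, independent of $k$, such that $B_{c_1}(y)\subset\Omega_k^+(s_k)$ for all $y\in B_\rho(\bar y)$ outside a set whose measure tends to zero. For large $k$ we may choose such a $y$ in $B_{c_1/2}(\bar y)$. Then $B_{c_1/2}(\bar y)\subset\Omega_k^+(s_k)$. The radius $c_1$ does not depend on the subsequence, and a covering argument gives (c).
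\end{proof}

A \emph{blow up} is a limit of \eqref{eq:Wk} with $s_k=T(x_0)$. Since $W_k(0)=0$, every sequence $r_k\to0$ has a subsequence that gives a blow up.

\begin{lemma}\label{lem:half}
Every blow up has the form $\frac f2(y\cdot\nu)_+^2$ with $|\nu|=1$.
\end{lemma}

\begin{proof}
Let $W$ be a blow up. Since $(x_0,T(x_0))\in\Gamma$, Lemma \ref{lem:blowup} shows that $0\in\p\{W=0\}$. By Theorem \ref{thm:obstacle} the set $\{W=0\}$ is convex. So
\[
\delta_W(R)=|\{W=0\}\cap B_R|/|B_R|
\]
is nonincreasing in $R$ and at most $1/2$. If $\inf_R\delta_W(R)>0$, then $W$ has the stated form, and $\delta_W\equiv1/2$.

Consider the continuous function $\delta(r)=|\{T>T(x_0)\}\cap B_r(x_0)|/|B_r|$. If $W$ is the blow up along $r_k$, then $\delta(r_kR)\to\delta_W(R)$ by Lemma \ref{lem:blowup}(a). So it suffices to prove that $\delta(r)\to1/2$ as $r\to0$.

By Lemma \ref{lem:typical}(c), some blow up $W$ has $\delta_W(1)>0$. A limit of $R^{-2}W(R\,\cdot)$ as $R\to0$ solves the obstacle problem, is not identically zero, and vanishes on an open cone. By Theorem \ref{thm:obstacle} it is a half-space solution. The Laplacians converge weakly, so $\delta_W(R)\to1/2$ as $R\to0$. Thus $\limsup_{r\to0}\delta(r)=1/2$.

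Suppose that $\liminf_{r\to0}\delta(r)<\eta<1/2$ for some $\eta>0$. Then there are $r_k<R_k\to0$ with
\[
\delta(r_k)=\eta,\qquad\delta\geq\eta\text{ on }[r_k,R_k],\qquad\delta(R_k)\to1/2.
\]
A blow up $W$ along a subsequence of $r_k$ has $\delta_W(1)=\eta$. If $R_k/r_k$ is bounded along this subsequence, then $\delta_W(R)=1/2$ for some $R\geq1$, which contradicts monotonicity. Otherwise $\delta_W\geq\eta$ everywhere, so $\delta_W\equiv1/2$, again a contradiction.
\end{proof}

\begin{proposition}\label{prop:first}
For almost every $x_0\in X$:
\begin{enumerate}[label=(\alph*)]
\item $x_0\in\Omega^+(t)$ for all $t>T(x_0)$ close to $T(x_0)$.
\item For every $\e>0$ and all small $r$, $u$ is $\e r$-flat in $B_r(x_0)$ at time $T(x_0)$.
\item If $u$ solves \eqref{eq:law} with {\rm(G1)--(G3)}, then $(x_0,T(x_0))$ is regular.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $s_k\to T(x_0)$ with $s_k>T(x_0)$, and put $r_k^2=w_{s_k}(x_0)$. By Lemma \ref{lem:typical}(d), $r_k>0$, and $r_k\to0$ because $u$ is bounded. Then $W_k(0)=1$, so every limit has $W(0)=1$. By Lemma \ref{lem:blowup}(c), $x_0\in\Omega^+(s_k)$ for large $k$. This proves (a). Part (b) follows from Lemmas \ref{lem:blowup} and \ref{lem:half}.

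For (c), we rotate and take $r_k\to0$ along which the blow up is $\frac f2(y_n)_+^2$. If $s_k\leq T(x_0)$, any limit of \eqref{eq:Wk} solves the obstacle problem and vanishes on $\{y_n\leq0\}$. By Theorem \ref{thm:obstacle} it is either zero or $\frac f2(y_n-A)_+^2$ for some $A\geq0$.

The integral of \eqref{eq:Wk} over $B_1$ is continuous and nondecreasing in the time $s_k$, and it vanishes when $s_k=t_*$. So we can choose $s_k^0<s_k^1<T(x_0)$ for which the limits have $A=1/2$ and $A=1/4$ respectively. For any $s_k\in[s_k^0,T(x_0)]$, every limit then has $A\in[0,1/2]$.

Let $\e_0>0$ be small. By Lemma \ref{lem:blowup}, for large $k$ and at every time in $[s_k^0,T(x_0)]$, the solution $u_k$ is $\e_0$-flat in $B_2$ with respect to $y_n-A$, for some $A\in[0,1/2]$. Since the phases are open, the same is true up to some time $s_k^2>T(x_0)$.

At all these times $u_k^\pm$ vanishes in $B_{1/4}(\mp e_n)$ and is harmonic in $B_{1/4}(\pm e_n)$. By \eqref{eq:supflux} and the mean value property, in the rescaled time,
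\[
\int_{s_k^0}^{s_k^2}\sup_{B_2}|u_k|\leq Cr_k^{-n}\bar\mu(B_{7r_k}(x_0)),\qquad\int_{s_k^0}^{s_k^1}u_k^+(e_n,\cdot)\to\frac f2\Big(\frac9{16}-\frac14\Big).
\]
So the integral hypotheses of Theorem \ref{thm:flat} hold with some $L$ that depends on $x_0$, but not on $\e_0$ or $k$. We choose $\e_0$ for this $L$, and then $k$ large. The theorem applies on $[s_k^1,s_k^2]$, and this interval contains $T(x_0)$ in its interior.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Apply Proposition \ref{prop:first} for every rational $t_*\in[0,1)$, and also with the phases exchanged. Let $x\notin\Gamma(0)$ lie outside the resulting countably many null sets, and suppose that $\bar\mu$ has a finite density $g(x)$ at $x$.

Start with $q_1=0$. Given a rational $q_j<1$ with $x\notin\Gamma(q_j)$, let $T_j$ be the first time after $q_j$ at which $x\in\Gamma$. We stop if there is no such time in $(q_j,1)$. Otherwise Proposition \ref{prop:first} applies at $(x,T_j)$. In particular there is a rational $q_{j+1}\in(T_j,1)$ such that $x$ lies in the other phase during $(T_j,q_{j+1}]$.

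The intervals $[q_j,T_j]$ are disjoint. By \eqref{eq:cost}, each of them contributes at least $cr^n$ to $\bar\mu(B_r(x))$ for small $r$. So the process stops after at most $Cg(x)$ steps, and the $T_j$ are all the times in $(0,1)$ with $(x,t)\in\Gamma$. This gives $N\leq Cg$ almost everywhere outside $\Gamma(0)$, and \eqref{eq:mass} gives the integral bound. The other assertions are those of Proposition \ref{prop:first}.\qed

\section{Further results}

The definition of solution allows $\Gamma$ to have positive measure. Theorem \ref{thm:main} shows that this cannot be created by the flow.

\begin{corollary}
Let $u$ solve \eqref{eq:harm}, \eqref{eq:extremal} in $B_1\times[0,1]$, with $|\Gamma(0)|=0$. Then $|\Gamma(t)|=0$ for every $t<1$, and $\p_t\one_{\Omega^+}$ is a locally finite measure.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}(b), $\Gamma(t)$ has density zero at almost every one of its points, so it is null. The second claim follows from the bound $N\leq Cg$.
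\end{proof}

With one phase, the singular set also carries no flux.

\begin{corollary}
Let $u$ solve \eqref{eq:harm}, \eqref{eq:law} with {\rm(G1)--(G3)} in $B_1\times[0,1]$. Suppose that $u^-\equiv0$ and $|\Gamma(0)|=0$. Then for almost every $t$, the measure $\Delta u(\cdot,t)$ is carried by the regular points of $\Gamma(t)$.
\end{corollary}

\begin{proof}
Let $\bar B_{20r}(x)\subset B_1$. If $\Gamma$ never meets $\bar B_r(x)$, then $\bar\mu(B_r(x))=0$. Otherwise let $t'$ be the last time at which it does. Lemma \ref{lem:balls}(b) with $\rho=4r$ gives $\int_0^{t'}u\,dt\leq Cr^2$ almost everywhere in $B_{2r}(x)$. Hence $\bar\mu(B_r(x))\leq Cr^n$. So $\bar\mu$ is absolutely continuous, and Theorem \ref{thm:main} gives $\mu(\Sigma)=0$.
\end{proof}

We close with what is not proved here. Our theorems apply to a given solution, and we do not address existence or uniqueness. The exceptional set in Theorem \ref{thm:main} is null, but we have no bound on its dimension. With two phases we do not estimate the flux through singular parts of the interface that stay at rest. Finally, \eqref{eq:cost} and Lemma \ref{lem:balls} use the linear growth of the law, so a law such as $V=|Du^+|^2-|Du^-|^2$ is not covered.

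\section{Appendix}

\subsection{Barriers}

\begin{lemma}\label{lem:slopes}
Let $v$ be a Borel function with $|v-x_n^+|\leq K\e$ on $\bar B_r(z)$, where $z\in\R^{n-1}$. Put $w=(v-x_n)/\e$, and let $\|\varphi\|_{C^3}\leq M$. Let $H$ be the bounded harmonic function in $B_r(z)\cap\{x_n>-\e\varphi(x')\}$ that vanishes on the graph and equals $v$ on the sphere. Then, as $\e\to0$,
\begin{alignat*}{2}
(H-x_n)/\e&=\Phi[\varphi,w]+o(1)&&\text{locally uniformly in }B_r^+(z),\\
|DH|&=1+\e\,\cN[\varphi,w]+o(\e)\qquad&&\text{on the graph over }B'_{r/2}(z).
\end{alignat*}
The errors depend only on $n,r,K,M$. If $v$ is subharmonic and vanishes below the graph, then $v\leq H$. If $v$ is nonnegative and harmonic above the graph, then $v\geq H$.
\end{lemma}

\begin{proof}
The function $\Phi_\e=(H-x_n)/\e$ is harmonic, is bounded by $K+M$, and equals $\varphi$ on the graph. By the Schauder estimates, $\Phi_\e$ and $\Phi=\Phi[\varphi,w]$ are bounded in $C^{2,1/2}$ up to the lower boundaries of their domains, away from the sphere.

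In $B_r(z)\cap\{x_n>M\e\}$ the difference $\Phi_\e-\Phi$ is bounded and harmonic. It vanishes on the sphere, and it is $O(\e)$ on compact subsets of the flat part of the boundary. So it tends to zero locally uniformly. By the $C^{2,1/2}$ bounds, $\p_n\Phi_\e$ on the graph converges to $\cN[\varphi,w]$. It remains to note that $|DH|=1+\e\p_n\Phi_\e+O(\e^2)$. The last two assertions are the maximum principle.
\end{proof}

\subsection{Flatness of the pressure}

A flat interface may contain thin channels in which the pressure is much larger than in the bulk. The next lemma shows that this effect disappears faster than we need.

\begin{lemma}\label{lem:pressure}
There are $\kappa\in(0,1/100)$, $K\geq1$ and $\delta_0>0$, depending on $n$ and $\alpha$, such that for every $\delta\leq\delta_0$ there is $k_0$ with the following property. Put $r_j=\kappa^j$ and $\e_j=\delta r_j^\alpha$, and let $k\geq k_0$. Let $v\geq0$ be bounded and subharmonic in $B_1$. Suppose that for $0\leq j\leq k$ there are affine functions $l_j$, with $|Dl_j|=1$ and $|l_j(0)|\leq r_j/10$, such that:
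\begin{enumerate}[label=(\alph*)]
\item in $B_{r_j}$, $v$ vanishes on $\{l_j<-\e_jr_j\}$ and is harmonic on $\{l_j>\e_jr_j\}$;
\item $|l_j-l_{j+1}|\leq C_n\e_jr_j$ in $B_{r_{j+1}}$, for $j<k$.
\end{enumerate}
Then either $\sup_{B_{r_k}}v\leq r_k^4\sup_{B_1}v$, or there is $a>0$ with $|v-al_k^+|\leq K\e_kr_ka$ in $B_{r_k}$.
\end{lemma}

\begin{proof}
Put $m_j=r_j^{-1}\sup_{B_{r_j}}v$. For $j<k$ let $H_j$ be harmonic in $B_{3r_j/4}\cap\{l_j>0\}$, equal to $v$ on the sphere and to zero on the plane, and extended by zero. Let $a_{j+1}\geq0$ be its normal derivative at the point of the plane nearest to the origin, and let $a_0=0$. Put
\[
E_j=r_j^{-1}\sup_{B_{r_j}}|v-a_jl_j^+|,\qquad\text{so that}\quad m_j\leq2a_j+E_j.
\]

A barrier gives $v\leq Cm_j(l_j+\e_jr_j)^+$ in $\bar B_{3r_j/4}$, and the same bound follows for $H_j$. By the maximum principle in $\{l_j>\e_jr_j\}$,
\[
|v-H_j|\leq C\e_jr_jm_j\quad\text{in }B_{3r_j/4}.
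\]
Apply the boundary $C^2$ estimate to $H_j-a_jl_j$ and to $H_j$. Since $H_j\geq0$, we have $\sup_{B_{r_j/2}}H_j\leq Cr_ja_{j+1}$. Together with (b), we obtain, with $C$ dimensional and $\delta$ small compared with $\kappa$,
\begin{align}
\label{eq:rec1}E_{j+1}&\leq C\kappa\min\{E_j,a_{j+1}\}+C\kappa^{-1}\e_jm_j,\\
\label{eq:rec2}|a_{j+1}-a_j|&\leq C(E_j+\e_jm_j).
\end{align}

Let $\beta=(1+\alpha)/2$. Fix $c_*\in(0,1)$ with $(1-c_*)\beta>\alpha$, and put $N=5/c_*$. Take $\kappa$ so small that $2C\kappa\leq\kappa^\beta$ and $C\sqrt\kappa\leq1/4$. We may assume that $m_k>0$. Call $j$ \emph{good} if $E_j\leq\sqrt\kappa\,a_j$.

If $j+1$ is not good, then \eqref{eq:rec1} gives $E_{j+1}\leq2C\kappa^{-1}\e_jm_j$. So for small $\delta_0$,
\[
m_{j+1}\leq3\kappa^{-1/2}E_{j+1}\leq\kappa^Nm_j.
\]
If $j$ is good, then $m_j\leq3a_j$, and $a_{j+1}\geq a_j/2>0$ by \eqref{eq:rec2}. By \eqref{eq:rec1},
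\[
\frac{E_{j+1}}{a_{j+1}}\leq\kappa^\beta\frac{E_j}{a_j}+C(\kappa)\e_{j+1}.
\]
In particular $j+1$ is good when $\delta_0$ is small.

Suppose that some $j_0\leq c_*k$ is good. Since $\beta>\alpha$, iteration gives
\[
E_k/a_k\leq\kappa^{\beta(1-c_*)k}+C(\kappa)\e_k\leq K\e_k
\]
for $k\geq k_0(\delta)$. This is the second alternative. If no such $j_0$ is good, then for large $k$
\[
\sup_{B_{r_k}}v\leq m_{\lfloor c_*k\rfloor}\leq\kappa^{N\lfloor c_*k\rfloor}m_0\leq r_k^4m_0,
\]
which is the first.
\end{proof}

The slope $a=a_k$ is a Poisson integral of $v$. So it is measurable in time when $v$ and the $l_j$ are, as Lemma \ref{lem:improve} requires.

\begin{thebibliography}{99}

\bibitem{AS} F. Abedin and R. W. Schwab. Regularity for a special case of two-phase Hele-Shaw flow via parabolic integro-differential equations. arXiv:2008.01272.

\bibitem{AK} T. Alazard and H. Koch. The Hele-Shaw semi-flow. arXiv:2312.13678.

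\bibitem{ACS96} I. Athanasopoulos, L. Caffarelli and S. Salsa. Regularity of the free boundary in parabolic phase-transition problems. \emph{Acta Math.}, 176:245--282, 1996.

\bibitem{ACS98} I. Athanasopoulos, L. Caffarelli and S. Salsa. Phase transition problems of parabolic type: flat free boundaries are smooth. \emph{Comm. Pure Appl. Math.}, 51:77--112, 1998.

\bibitem{Blank} I. Blank. Sharp results for the regularity and stability of the free boundary in the obstacle problem. \emph{Indiana Univ. Math. J.}, 50:1077--1112, 2001.

\bibitem{Caf98} L. Caffarelli. The obstacle problem revisited. \emph{J. Fourier Anal. Appl.}, 4:383--402, 1998.

\bibitem{CKS} L. Caffarelli, L. Karp and H. Shahgholian. Regularity of a free boundary with application to the Pompeiu problem. \emph{Ann. of Math.}, 151:269--292, 2000.

\bibitem{CG} H. A. Chang-Lara and N. Guillen. From the free boundary condition for Hele-Shaw to a fractional parabolic equation. arXiv:1605.07591.

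\bibitem{CGS} H. A. Chang-Lara, N. Guillen and R. W. Schwab. Some free boundary problems recast as nonlocal parabolic equations. arXiv:1807.02714.

\bibitem{CJK07} S. Choi, D. Jerison and I. Kim. Regularity for the one-phase Hele-Shaw problem from a Lipschitz initial surface. \emph{Amer. J. Math.}, 129:527--582, 2007.

\bibitem{CJK09} S. Choi, D. Jerison and I. Kim. Local regularization of the one-phase Hele-Shaw flow. \emph{Indiana Univ. Math. J.}, 58:2765--2804, 2009.

\bibitem{CKM} C. Collins, I. Kim and S. Munoz. Space-time geometry of Hele-Shaw flow. arXiv:2608.16509.

\bibitem{DS} D. De Silva. Free boundary regularity for a problem with right hand side. \emph{Interfaces Free Bound.}, 13:223--238, 2011.

\bibitem{DFS} D. De Silva, N. Forcillo and O. Savin. Perturbative estimates for the one-phase Stefan problem. \emph{Calc. Var. Partial Differential Equations}, 60, 2021.

\bibitem{EJ} C. M. Elliott and V. Janovsk\'y. A variational inequality approach to Hele-Shaw flow with a moving boundary. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 88:93--107, 1981.

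\bibitem{Evans} L. C. Evans. The perturbed test function method for viscosity solutions of nonlinear PDE. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 111:359--375, 1989.

\bibitem{FGJ} F. Ferrari, D. Giovagnoli and D. Jesus. A transmission problem arising from the two-phase Stefan problem. arXiv:2608.24734.

\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra. Generic regularity of free boundaries for the obstacle problem. \emph{Publ. Math. IH\'ES}, 132:181--292, 2020.

\bibitem{Kim03} I. Kim. Uniqueness and existence results on the Hele-Shaw and the Stefan problems. \emph{Arch. Ration. Mech. Anal.}, 168:299--328, 2003.

\bibitem{Kim06} I. Kim. Regularity of the free boundary for the one phase Hele-Shaw problem. \emph{J. Differential Equations}, 223:161--184, 2006.

\bibitem{KP} I. Kim and N. Po\v z\'ar. Viscosity solutions for the two-phase Stefan problem. \emph{Comm. Partial Differential Equations}, 36:42--66, 2011.

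\bibitem{KZ} I. Kim and Y. P. Zhang. Regularity of Hele-Shaw flow with source and drift. arXiv:2210.14274.

\bibitem{KLV} J. R. King, A. A. Lacey and J. L. V\'azquez. Persistence of corners in free boundaries in Hele-Shaw flow. \emph{European J. Appl. Math.}, 6:455--490, 1995.

\bibitem{PSU} A. Petrosyan, H. Shahgholian and N. Uraltseva. \emph{Regularity of free boundaries in obstacle-type problems}. Graduate Studies in Mathematics 136, American Mathematical Society, 2012.

\bibitem{Sil} L. Silvestre. On the differentiability of the solution to the Hamilton-Jacobi equation with critical fractional diffusion. \emph{Adv. Math.}, 226:2020--2039, 2011.

\bibitem{Zhang} Y. P. Zhang. $C^1$-regularity of the free boundary for Hele-Shaw flow with source and drift. arXiv:2604.26906.

\end{thebibliography}

\end{document}
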